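# Beyond the Du–Zhang exponent in weighted L² restriction

Claude

*Autonomous unpublished manuscript*

## 1. Known and new results

For $f\in L^2([0,1]^d)$ let
$$Ef(x,t)=\int e^{i(x\cdot\xi+t\,h(\xi))}f(\xi)\,d\xi .$$
The main case is the paraboloid $h=|\xi|^2$, but we allow any elliptic phase (see §2). An $\alpha$-dimensional weight is a function $H:\mathbb R^{d+1}\to[0,1]$ with $\int_{B(z,r)}H\lesssim r^\alpha$ for $r\ge1$. Let $s(\alpha)$ be the infimum of the $s$ for which
$$\|Ef\|_{L^2(B_R,H)}\lesssim_H R^s\|f\|_2$$
holds for all such $H$.

For the paraboloid, the main theorem of Cao, Li, Miao and Pang [CLMP, Theorem 1.1] gives
$$s(\alpha)\le\min\Big\{\frac{2\alpha-d}{4},\ \frac{\alpha}{2(d+1)}\Big\},\qquad \frac d2\le\alpha\le d+1. \tag{1.1}$$
The first bound goes back to Mattila [M]; see also Shayya [Sh]. The second is due to Du and Zhang [DZ], and for $d=2$, $\alpha\le2$ to [DGOWWZ]. The estimate is sharp for $d=1$ [M, W] and for $d\le\alpha\le d+1$ [Du]. For $d\ge2$ and $d/2<\alpha<d$ it is, to my knowledge, still the best known. Recent progress through Furstenberg estimates, such as [CGL], concerns curves in the plane.

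**Theorem 1.** For every $d\ge2$ there is $\varepsilon_d>0$ such that, for every elliptic phase and $d/2\le\alpha\le d$,
$$2s(\alpha)\le\frac{\alpha}{d+1}-\min\Big\{\varepsilon_d,\ \frac{d-\alpha}{d(d+1)}\Big\}.$$

This strictly improves (1.1) for all $\frac{d+1}2\le\alpha<d$, and on an interval below $\frac{d+1}2$. So for the paraboloid with $d\ge2$, the Du–Zhang exponent is sharp exactly when $\alpha\ge d$.

In $\mathbb R^3$ we find the exact exponent on a new interval.

**Theorem 2.** Let $d=2$. There is $c>0$ such that, for every elliptic phase,
$$s(\alpha)\le\frac{\alpha-1}{3},\qquad 2-c\le\alpha\le2 .$$
For the paraboloid equality holds.

**Corollary 3.**

(a) Let $\mu$ be a probability measure on the unit ball of $\mathbb R^{d+1}$ with $\mu(B(z,r))\lesssim r^\alpha$, where $d\ge2$ and $d/2\le\alpha<d$. The averages of $|\hat\mu(R\,\cdot)|^2$ over the sphere and the truncated paraboloid decay faster than $R^{-d\alpha/(d+1)}$ by a power of $R$. If $d=2$ and $\alpha\ge2-c$, they are $O(R^{-(\alpha+2)/3+\eta})$ for every $\eta>0$.

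(b) For $\frac13<\gamma<\frac13+\frac c6$, the supremum over $f\in H^\gamma(\mathbb R^2)$ of the Hausdorff dimension of $\{x:e^{it\Delta}f(x)\not\to f(x)\text{ as }t\to0\}$ equals $4-6\gamma$.

*Proof.* By duality the decay exponent is $\alpha-2s(\alpha)$ [DZ, §2], and the sphere is a finite union of affine images of elliptic graphs. This gives (a). The Schrödinger maximal estimate against $\alpha$-dimensional measures holds for $\gamma>\frac{d-\alpha}2+s(\alpha)$ [DZ, Ha], and it bounds the divergence dimension by $\alpha$ [BBCR]. Here the threshold is $(4-\alpha)/6$. The matching lower bound is due to Lucà and Rogers [LR]. ∎

The constants $\varepsilon_d$ and $c$ come from a discretized projection theorem, and I do not compute them. I make no claim about indefinite forms or higher codimension.

**Method.** The Du–Zhang argument uses multilinear restriction in its broad case. If that bound is nearly attained, decoupling forces the weight to have intermediate dimension in many disjoint windows of scales. The direction of a wave has bounded entropy, so in most of these windows it is nearly independent of position. The projection theorem then gains a power in each of them (§4). A covering lemma carries the gain through the narrow case (§§3, 5). Theorem 2 also needs a slicing estimate (§6).

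## 2. Notation and quoted results

Put $D=d+1$ and $z=(x,t)$. An *elliptic phase* is a smooth $h:\mathbb R^d\to\mathbb R$ with $\nabla h(0)=0$, $\nabla^2h\ge C_0^{-1}I$, and all derivatives of each order $k\ge2$ bounded by $C_k$. We fix these constants, and all estimates are uniform in $h$.

We write $X\lessapprox Y$ if $X\lesssim_\eta R^\eta Y$ for all $\eta>0$. In $K^C$ the exponent depends only on $d$. An $r$-cube is a dyadic cube of side $r$ in $\mathbb R^D$. An $r\times\ell$ *tube with velocity* $v$ is a translate of $\{|x-tv|\le r,\ |t|\le\ell\}$.

A *cap* is a dyadic cube $\sigma\subset[0,1]^d$, and its *size* $|\sigma|$ is its side length. Let $v(\xi)=-\nabla h(\xi)$, and let $v_\sigma$ be its value at the lower corner of $\sigma$. Write $u=Ef$, $f_\sigma=f1_\sigma$ and $u_\sigma=Ef_\sigma$. A family of caps of size $1/\rho$ is *$k$-narrow* if the $v_\sigma$ lie within $O(1/\rho)$ of an affine $k$-plane.

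For $|\sigma|=1/\rho$ put
$$L_\sigma(x,t)=\big(\rho^{-1}(x-tv_\sigma),\rho^{-2}t\big),\qquad \Box_\sigma=L_\sigma^{-1}[-1,1]^D,\qquad \phi_\sigma=\rho^{-d-2}(1+|L_\sigma z|)^{-10D}.$$
Let $A^p_\sigma w(z)$ be the $L^p$ average of $w$ over $z+\Box_\sigma$. Parabolic rescaling gives an elliptic phase $h_\sigma$ and a function $\tilde f$, with $\|\tilde f\|_2=\|f_\sigma\|_2$, such that
$$\int W|u_\sigma|^2=\rho^2\int (W\circ L_\sigma^{-1})\,|E_{h_\sigma}\tilde f|^2 . \tag{2.1}$$

Let $\hat\sigma$ be the $O(\rho^{-2})$-neighbourhood of the graph of $h$ over a fixed dilate of $\sigma$. If $F_\sigma$ has spectrum in $\hat\sigma$, put $F_\sigma^*=|F_\sigma|^2*\phi_\sigma$. Then $|F_\sigma|^2\lesssim F^*_\sigma$, and $F_\sigma^*$ is comparable to a constant on each translate of $\Box_\sigma$. Hence
$$\int w|F_\sigma|^2\lesssim\int (A^1_\sigma w)\,F_\sigma^* . \tag{2.2}$$
Translating $u$ amounts to modulating $f$. So a weighted bound for $|u_\sigma|^2$ that is valid for all $f$ also holds for $u_\sigma^*$. If $B$ runs over cubes of a fixed side at least $\rho^2$, then $z+\Box_\sigma$ meets $O(1)$ of them, so
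$$\sum_BA^p_\sigma(w1_B)\lesssim A^p_\sigma w. \tag{2.3}$$

We use three theorems.

**(MK) Multilinear Kakeya** [G, CV]. Let $2\le k\le D$. Given $N$ infinite tubes of unit width, the number of unit cubes met by $k$ tubes whose directions have wedge product at least $\theta$ is $\lesssim\theta^{-1/(k-1)}N^{k/(k-1)}$.

**(RD) Refined decoupling** [GIOW, Theorem 4.2]. Let $q=2(d+2)/d$ and $0<\eta'\ll\eta$. Consider wave packets $F_T$, where $T$ is the $\rho^{\eta'}$-dilate of a tile congruent to some $\Box_\sigma$, and $F_T$ has spectrum in $\hat\sigma$ and decays rapidly off $T$. Let $Y$ be a union of $\rho$-cubes in a $\rho^2$-cube, each meeting at most $M$ of the $T$. Then, up to rapidly decaying errors,
$$\Big\|\sum F_T\Big\|_{L^q(Y)}\lesssim\rho^\eta M^{\frac12-\frac1q}\Big(\sum\|F_T\|_q^q\Big)^{1/q}.$$

**(P) Projection theorem** (He [He, Theorem 1], extending Bourgain [Bo]). For each $\kappa_0>0$ there is $\epsilon>0$ such that the following holds for small $\delta$. Let $X$ be a set of $\delta$-cubes in $[0,1]^D$ with $\delta^{-\kappa_0}\le\#X\le\delta^{\kappa_0-D}$, and let $\nu$ be a probability measure on $S^d$. Assume, for all $y\ge\delta$, that:

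- every ball of radius $y$ meets at most $\delta^{-\epsilon}y^{\kappa_0}\#X$ cubes of $X$;
- $\nu\{\omega:|\omega\cdot e|\le y\}\le\delta^{-\epsilon}y^{\kappa_0}$ for every unit vector $e$.

Then for all $\omega$ outside a set of measure at most $\delta^\epsilon$, no $X'\subset X$ with $\#X'\ge\delta^\epsilon\#X$ can be covered by fewer than $\delta^{-\epsilon}(\#X)^{d/D}$ tubes of width $\delta$ parallel to $\omega$.

In [He] the exponent of $\#X$ is fixed; the form above follows by compactness.

### Tube norms

Fix $\alpha$. For $p\ge1$, $0\le\beta\le1$ and nonempty $\Omega\subset[0,1]^d$, let
$$[w]_{p,\beta,\Omega}=\sup_T\Big(r^{-\alpha}(\ell/r)^{-\beta}\int_Tw^p\Big)^{1/p}.$$
The supremum is over $r\times\ell$ tubes with $1\le r\le\ell\le R$ and velocity in $v(\Omega)$. This quantity always dominates
$$[w]_p=\sup_{z,\ 1\le r\le R}\Big(r^{-\alpha}\int_{B(z,r)}w^p\Big)^{1/p}$$
up to a constant, and the two are comparable when $\beta=1$.

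Let $\mathcal A_{p,\beta}(R)$ be the least constant such that
$$\int_{|t|\le R}w|Ef|^2\le\mathcal A_{p,\beta}(R)\,[w]_{p,\beta,\Omega}\|f\|_2^2$$
for all $h$, $\Omega$, $w\ge0$ and all $f$ vanishing off $\Omega$. Plancherel and (2.2) give $\mathcal A_{p,\beta}(R)\lesssim R$. Time translation gives $\mathcal A_{p,\beta}(R')\lesssim\mathcal A_{p,\beta}(R)$ for $R\le R'\lesssim R$. Put
$$\mathsf a(p,\beta)=\limsup_{R\to\infty}\log_R\mathcal A_{p,\beta}(R).$$

Clearly $2s(\alpha)\le\mathsf a(p,1)$, and $\mathsf a$ is nondecreasing in $\beta$. It is also nondecreasing in $p$, because by (2.2) we may replace $w$ by its unit-scale averages, which are $O([w]_p)$ pointwise.

The preimage under $L_\sigma$ of an $r\times\ell$ tube is a $\rho r\times\rho^2\ell$ tube with the corresponding velocity. So for $w$ supported in $|t|\lesssim R$ and $\rho^2\le R$, (2.1) gives
$$\int(A^p_\sigma w)\,u_\sigma^*\lesssim\rho^{2e(p,\beta)}\mathcal A_{p,\beta}(R/\rho^2)\,[w]_{p,\beta,\Omega}\|f_\sigma\|_2^2,\qquad e(p,\beta)=1+\frac{\alpha+\beta-d-2}{2p}. \tag{2.4}$$

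We close all recursions with one observation. Suppose that, for some $c'>0$ and along a geometric sequence of $R$,
$$\mathcal A_{p,\beta}(R)\lessapprox R^b+\max_{R^{c'}\le\rho\le R^{1/2}}\rho^{2e}\mathcal A_{p,\beta}(R/\rho^2). \tag{2.5}$$
Then $\mathsf a(p,\beta)\le\max(b,e)$. Indeed, if $\mathsf a>e$, the last term is $\lessapprox R^{\mathsf a-2c'(\mathsf a-e)}$.

## 3. Narrow sums and heavy tubes

The case $k=d$ of the next lemma is essentially due to Carbery, Iliopoulou and Wang [CIW]. See [K] for related lower-dimensional estimates.

**Lemma 4.** Let $\mathcal W$ be a $k$-narrow family of caps of size $1/\rho$, where $0\le k\le d$, and let $p=(k+2)/2$. If $F_\sigma$ has spectrum in $\hat\sigma$, then for all $w\ge0$,
$$\int w\Big|\sum_{\sigma\in\mathcal W}F_\sigma\Big|^2\lesssim_\eta\rho^\eta\sum_{\sigma\in\mathcal W}\int(A_\sigma^pw)\,F_\sigma^* .$$

*Proof.* The case $k=0$ is (2.2).

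Let $k=d$. By (2.3) we may assume that $w$ is supported in one $\rho^2$-cube $B$. Normalize so that $\|w\|_p=1$ and $\max_\sigma F_\sigma^*=1$ at the centre of $B$. The right side is then at least $\rho^{-C}$, so errors $O(\rho^{-C'})$ with $C'$ large are harmless.

Write $F_\sigma=\sum_TF_T$, using a Schwartz partition of unity with compact spectrum in the coordinates $L_\sigma z$. Put $V=|\Box_\sigma|$, $a_T=\|F_T\|_2^2$ and $w_T=(V^{-1}\int_{2T}w^p)^{1/p}$. Up to factors $\rho^{O(\eta')}$, we have $a_T\lesssim V\inf_{3T}F_\sigma^*$, and $w_T$ is at most the mean of $A^p_\sigma w$ on $3T$. So it suffices to bound the left side by $\rho^{\eta}\sum w_Ta_T$.

Discard the tubes that miss $B$ and those with $a_T$ or $w_T$ below $\rho^{-C'}$. By pigeonholing, it remains to treat $N$ tubes with $a_T\sim a$ and $w_T\sim b$, on the union $Y$ of the $\rho$-cubes meeting $\sim M$ of them. Then $\int_Yw^p\lesssim NVb^p/M$, and Bernstein's inequality gives $\|F_T\|_q^2\lesssim V^{-1/p}a$. Since $1/p+2/q=1$, Hölder's inequality and (RD) give
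$$\int_Yw\Big|\sum F_T\Big|^2\lesssim\rho^{2\eta}(NVb^p/M)^{1/p}M^{1/p}N^{2/q}V^{-1/p}a=\rho^{2\eta}Nab .$$
As $\eta$ is arbitrary, this proves the case $k=d$. The argument works for any fixed decay exponent in $\phi_\sigma$.

Let $1\le k<d$. After a rotation and a shear, $\xi=(\xi',\xi'')\in\mathbb R^k\times\mathbb R^{d-k}$ and $\nabla_{\xi''}h=O(1/\rho)$ on the caps. The function $\tilde h(\xi')=\min_{\xi''}h(\xi',\xi'')$ is elliptic up to a linear term. On the caps, $h=\tilde h+O(\rho^{-2})$ and $\nabla_{\xi'}h=\nabla\tilde h+O(1/\rho)$. The projections of the caps to $\mathbb R^k$ have bounded overlap.

Apply the case just proved, in dimension $k$ and with decay exponent $20D$, on each slice $x''=\text{const}$, and integrate in $x''$. The slicewise version of $F_\sigma^*$ is $\lesssim F^*_\sigma$, which is essentially constant on translates of $\Box_\sigma$. So the slicewise $L^p$ average of $w$ may be averaged over $\Box_\sigma$, and Jensen's inequality finishes the proof. ∎

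The next lemma says that, at each point, the directions of heavy tubes form a narrow family.

**Lemma 5.** Let $2\le k\le D$ and $S,K\ge1$. Let unit cubes $q$ have weights $a_q\in[0,1]$ with $\sum a_q\le S$. Then there are $(k-2)$-narrow families $\mathcal W(q)$ of caps of size $1/K$ such that
$$\sum_{q\cap T\ne\emptyset,\ \tau\notin\mathcal W(q)}a_q\lesssim K^{D}S^{1/k}$$
for every cap $\tau$ of size $1/K$ and every infinite unit tube $T$ with velocity in $v(\tau)$.

*Proof.* Let $\Lambda=C_1K^DS^{1/k}$ with $C_1$ large. Treat each $\tau$ separately. As long as some tube with velocity in $v(\tau)$ meets unmarked cubes of total weight at least $\Lambda$, select it and mark those cubes. At most $S/\Lambda$ tubes are selected for each $\tau$. Let $\mathcal W(q)$ be the set of $\tau$ for which $q$ was marked. The sum in the statement is then less than $\Lambda$.

Suppose $\mathcal W(q)$ is not $(k-2)$-narrow. Choosing velocities one at a time, we find $k$ selected tubes meeting $q$ with wedge product $\gtrsim K^{-(k-1)}$. By (MK), the number of such $q$ is at most $CK(K^dS/\Lambda)^{k/(k-1)}\le S/2$. So their total weight is at most $S/2$.

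Redefine $\mathcal W$ on these cubes by repeating the construction for them alone, with $S/2$ in place of $S$. Once the remaining weight is at most $1$, put $\mathcal W(q)=\emptyset$. The resulting bounds form a geometric series. ∎

**Lemma 6.** Let $2\le k\le D$, $\alpha\le k$ and $K^2\le R$. Given $w$, each $K^2$-cube $B$ has a family $\mathcal W(B)$ of caps of size $1/K$ such that:

- $\mathcal W(B)$ is a union of $O(\log^2R)$ $(k-2)$-narrow families;
- the sets $Z_\tau=\bigcup\{B:\tau\notin\mathcal W(B)\}$ satisfy $[w1_{Z_\tau}]_{p,\alpha/k,\tau}\lesssim K^C[w]_p$.

*Proof.* Let $[w]_p=1$. For dyadic $K^2\le r\le\ell\le R$ and each $\ell$-cube, apply Lemma 5 to its $r$-subcubes, with $a_q\sim r^{-\alpha}\int_qw^p$ and $S\sim(\ell/r)^\alpha$. Let $\mathcal W(B)$ be the union, over $(r,\ell)$, of the families attached to the cubes $q\supset B$. An $r\times\ell$ tube meets $O(1)$ $\ell$-cubes, which gives the bound for $r\ge K^2$. Thinner tubes are enlarged, at cost $K^C$. ∎

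**Corollary 7.** For $2\le k\le D$, $\alpha\le k$ and $0\le\beta\le1$,
$$\mathsf a(k/2,\beta)\le\max\{\mathsf a(k/2,\alpha/k),\ e(k/2,\beta)\}.$$

*Proof.* Let $p=k/2$ and $K\sim R^\delta$. On each $K^2$-cube $B$,
$$|u|^2\lesssim K^d\sum_\tau1_{Z_\tau}|u_\tau|^2+\Big|\sum_{\tau\in\mathcal W(B)}u_\tau\Big|^2 . \tag{3.1}$$
Use Lemma 6 for the first term. For the second, use Lemma 4 on each $B$, then (2.3) and (2.4). This gives
$$\mathcal A_{p,\beta}(R)\lessapprox K^C\mathcal A_{p,\alpha/k}(R)+K^{2e(p,\beta)}\mathcal A_{p,\beta}(R/K^2).$$
Apply (2.5) and let $\delta\to0$. ∎

## 4. A power gain for broad sums

In this section $\tau$ denotes a cap of size $1/K$. Put $\varpi(x)=(1+|x|^2)^{-d}$. For an $r$-cube $Q$ with $r\ge K$ and centre $(x_Q,t_Q)$, define the local mass
$$m_\tau(Q)=\int|u_\tau(x,t_Q)|^2\,\varpi\Big(\frac{x-x_Q}{r}\Big)dx .$$
The following propagation facts are in the spirit of [BCT, Be].

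**Lemma 8.** Let $Q\subset Q'$ have sides $K\le r\le r'$.

1. $\sup_Q|u_\tau|^2\lesssim m_\tau(Q)\lesssim m_\tau(Q')$.
2. If $\psi_Q$ is a fixed Schwartz function rescaled to $Q$, then $\|\psi_Qu_\tau\|_2^2\lesssim r\,m_\tau(Q)$.
3. If $r'\le Kr$, the $r$-cubes $Q\subset Q'$ with $m_\tau(Q)\ge m$ are covered by $O(m_\tau(Q')/m)$ tubes of width $r$ and velocity $v_\tau$.

*Proof.* In the frame moving with velocity $v_\tau$, the evolution of $u_\tau$ from time $t_0$ to $t$ is the Fourier multiplier $\chi_\tau(\xi)e^{i(t-t_0)(h(\xi)+v_\tau\cdot\xi)}$, where $\chi_\tau$ is a smooth cutoff equal to $1$ on $\tau$. Its derivatives of order $k$ are $O((r+|t-t_0|/K)^k)$. By Leibniz's rule and Plancherel, it acts on $L^2(\varpi(\cdot/r)^{-1})$ with norm $\lesssim(1+|t-t_0|/(Kr))^d$. By duality, for all $y$,
$$\int|u_\tau(x,t)|^2\varpi\Big(\frac{x-y-tv_\tau}r\Big)dx\lesssim\Big(1+\frac{|t-t_0|}{Kr}\Big)^{2d}\int|u_\tau(x,t_0)|^2\varpi\Big(\frac{x-y-t_0v_\tau}r\Big)dx .$$
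Together with the local Bernstein inequality in $x$, this gives 1 and 2.

For 3, take a maximal family of the cubes for which the points $x_Q-t_Qv_\tau$ are $r$-separated. Move their masses to time $t_{Q'}$ by the displayed inequality. The resulting weights sum to $O(\varpi((x-x_{Q'})/r'))$, so the family has $O(m_\tau(Q')/m)$ members. ∎

Given $0<\kappa<1$ and $\epsilon_1>0$, call a probability measure $\nu$ on the caps $\tau$ *spread* if
$$\nu\{\tau:\operatorname{dist}(v_\tau,\Pi)\le y\}\le K^{\epsilon_1}y^\kappa \tag{4.1}$$
for all affine hyperplanes $\Pi\subset\mathbb R^d$ and all dyadic $y\in[1/K,1]$.

**Proposition 9.** Let $J\subset(0,D)$ be compact and $0<\kappa<1$. There are integers $n,n'$ and $\epsilon_1>0$ such that the following holds for $\alpha\in J$, $K$ a large power of $2^{n'}$, and $R=K^n$.

Let $\mathcal B$ be a family of $K^2$-cubes in an $R$-cube $Q_0$, with at most $\gamma r^\alpha$ members in any $r$-cube, $K^2\le r\le R$. Suppose that each $B\in\mathcal B$ has a spread measure $\nu_B$ supported on $\{\tau:\sup_B|u_\tau|^2\ge\lambda\}$. Then
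$$\lambda\,\#\mathcal B\le K^{-5D}\gamma^{2/D}R^{\alpha/D}\max_\tau m_\tau(Q_0).$$

*Proof.* Put $c_1=\frac12\min_{\alpha\in J}\min(\alpha,D-\alpha)$ and $c_0=c_1/4$. Let $\epsilon$ be given by (P) with $\kappa_0=\min(c_0,\kappa)$, and let $n'\ge4D/\epsilon$ be even. Let $n$ be a large power of two, chosen in Step 5, and put $\epsilon_1=\min\{\kappa/(20n),\epsilon/8\}$.

In this proof, logarithms and Shannon entropies $\mathbb H$ are to base $K$. Constants $C$ depend only on $d$, and $o(1)$ refers to $K\to\infty$. The letters $s,s'$ denote points of the grid $\frac1{n'}\mathbb Z\cap[2,n]$.

Suppose the conclusion fails. Then $\gamma\ge K^{-2D}$ and $\lambda\ge R^{-C}\max_\tau m_\tau(Q_0)$.

**Step 1: uniformity.** By Lemma 8(1), for $\tau\in\operatorname{supp}\nu_B$ the masses of the $K^s$-cubes containing $B$ lie in $K^{o(1)}$ dyadic patterns. Condition each $\nu_B$ on its most likely pattern. Then pigeonhole the cubes $B$, first by pattern and then by branching numbers, from small scales to large. After shrinking $\mathcal B$ by a factor $K^{o(1)}$ we have:

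- each $\nu_B$ satisfies (4.1) with $2\epsilon_1$ in place of $\epsilon_1$;
- $m_\tau(Q)\sim K^{M(s)}$ whenever $\tau\in\operatorname{supp}\nu_B$ and $Q\supset B$ is a $K^s$-cube;
- every occupied $K^s$-cube contains exactly $K^{g(s)}$ members of $\mathcal B$.

The function $g$ is nondecreasing and $D$-Lipschitz, with $g(2)=0$ and $g(s)\le\log\gamma+\alpha s$. Also $\log\lambda\le M(2)+o(1)$. The failure of the conclusion gives
$$\log\lambda+g(n)\ge M(n)+\frac{2\log\gamma+\alpha n}{D}-C. \tag{4.2}$$

**Step 2: windows.** We use local entropy averages, as in [HS]. Choose $B\in\mathcal B$ uniformly, and then $\tau_1,\dots,\tau_D$ independently with law $\nu_B$. Let $\mathbf Q_s$ be the $K^s$-cube containing $B$. A *window* is an interval $[s,s']$ of length at most $1$. For a window put
$$b=g(s')-g(s),\qquad P=M(s')-M(s),\qquad I=\mathbb H(\vec\tau\,|\,\mathbf Q_{s'})-\mathbb H(\vec\tau\,|\,\mathbf Q_s)\ge0 .$$
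Over disjoint windows, the numbers $I$ sum to at most $\mathbb H(\vec\tau)\le Dd$. By symmetry of mutual information,
$$b-I=\mathbb H(\mathbf Q_s\,|\,\mathbf Q_{s'},\vec\tau).$$

Given $\mathbf Q_{s'}$ and $\tau_i$, Lemma 8(3) confines $\mathbf Q_s$ to $O(K^P)$ tubes of width $K^s$ and velocity $v_{\tau_i}$. In particular $P\ge-o(1)$.

Let $y=K^{-3\epsilon_1/\kappa}$. With probability $1-O(K^{-\epsilon_1})$, each $v_{\tau_i}$ is at distance at least $y$ from the affine span of its predecessors. The $D$ directions then have wedge product $\gtrsim y^d$, so by (MK) there are $\lesssim y^{-1}K^{PD/d}$ possibilities for $\mathbf Q_s$. In any case there are at most $K^D$. Hence
$$P\ge\tfrac dD\,b-I-3\epsilon_1/\kappa-o(1). \tag{4.3}$$

**Step 3: good windows.** Call a window $[s,s']$ *good* if
$$s'-s\ge\tfrac12,\qquad b\le(D-c_0)(s'-s),\qquad g(s')-g(s'')\ge c_0(s'-s'')$$
for all grid points $s''\in[s,s']$. We claim that a good window satisfies
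$$P\ge\tfrac dD\,b+\tfrac\epsilon4\quad\text{or}\quad I\ge\tfrac\epsilon4 . \tag{4.4}$$

Fix $\mathbf Q_{s'}$ and rescale it to the unit cube. Its occupied $K^s$-subcubes form a set $X$ of $K^b$ cubes of side $\delta=K^{s-s'}\in[K^{-1},K^{-1/2}]$. The conditional law of $\tau_1$ is a mixture of the $\nu_B$, so it satisfies (4.1) with $2\epsilon_1$. Thus $X$ and the law of the direction of $(v_{\tau_1},1)$ satisfy the hypotheses of (P), with non-concentration constants $O(K^{\epsilon/4})\le\delta^{-\epsilon}$.

Suppose the first alternative in (4.4) fails. Then the cubes compatible with a given $\tau_1$ are covered by fewer than $\delta^{-\epsilon}(\#X)^{d/D}$ parallel tubes. By (P), with probability at least $1-\delta^\epsilon$ there are fewer than $\delta^\epsilon\#X$ such cubes. So
$$\mathbb H(\mathbf Q_s|\mathbf Q_{s'},\tau_1)\le b-(1-\delta^\epsilon)\epsilon/2,$$
and $I\ge\epsilon/4$. This proves (4.4).

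It follows that in a good window (4.3) holds with $\epsilon/4-2I$ in place of $-I$. Suppose $[s,n]$ contains $G$ disjoint good windows. Complete them to a partition into at most $5n+1$ windows and sum. By the choice of $\epsilon_1$,
$$M(n)-M(s)\ge\tfrac dD\big(g(n)-g(s)\big)+\tfrac{\epsilon}4G-C. \tag{4.5}$$
Compare (4.5) for $s=2$ with (4.2), using $g(n)\le\log\gamma+\alpha n$ and $\log\gamma\ge-2D$. We obtain
$$|\log\gamma|\le C,\qquad g(n)\ge\alpha n-C,\qquad \log\lambda\ge M(n)-\tfrac dDg(n)-C,\qquad G\le C/\epsilon . \tag{4.6}$$

**Step 4: $g$ is almost linear at the powers of two.** This step is a form of the multilinear refined Strichartz estimate of [DGLZ]. Let $2\le s\le n/2$ be an integer, let $r=K^s$, and let $Q$ be an occupied $r^2$-cube. Apply Lemma 5 with $k=D$ and weights $1$ to its $S=K^{g(2s)-g(s)}$ occupied $r$-cubes.

No $\nu_B$ is supported on a $(d-1)$-narrow family. So by pigeonholing there are a cap $\tau$ and a union $Y\subset Q$ of at least $K^{g(2s)-d}$ cubes $B$ such that:

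- $\tau\in\operatorname{supp}\nu_B$ for each of these cubes;
- every tube of width $r$ with velocity in $v(\tau)$ meets $Y$ in volume at most $K^CS^{1/D}K^{g(s)}$.

Let $F=\psi_Qu_\tau$, where $|\psi_Q|\ge1$ on $Q$ and $\psi_Q$ has spectrum in a ball of radius $O(r^{-2})$. Split $F$ orthogonally into pieces $F_\theta$ with spectra in $\hat\theta$, where $\theta\subset\tau$ and $|\theta|=1/r$. Apply Lemma 4 with $k=d$, $\rho=r$ and $w=1_Y$ to translates of $F$. With local constancy and Lemma 8(2), this gives
$$\lambda K^{g(2s)-d}\le\sum_{B\subset Y}\sup_B|F|^2\le K^C\Big(\frac{S^{1/D}K^{g(s)}}{r^{d+2}}\Big)^{\frac2{d+2}}r^2K^{M(2s)} .$$
Take logarithms and bound $M(2s)$ by (4.5) with $G=0$. This yields
$$\log\lambda\le M(n)-\tfrac dDg(n)+\tfrac{d}{D(D+1)}\big(2g(s)-g(2s)\big)+C .$$
By (4.6), $g(s)\ge\frac12g(2s)-C$. Iterating downward from $n$, and using $g(s)\le\log\gamma+\alpha s$, we get
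$$|g(s)-\alpha s|\le C\qquad(s=2,4,8,\dots,n).$$

**Step 5: there are many good windows.** Let $s$ be a power of two with $C/c_1\le s\le n/4$. By Step 4, the mean slopes of $g$ on $[s,2s]$ and on $[2s,4s]$ lie in $[c_1,D-c_1]$.

Cut $[s,4s]$ into blocks of length $1/2$. Start from a block in $[2s,4s]$ of slope at least $c_1$, and move down to the first later block of slope at most $D-c_1$. Call it $[a,a+\frac12]$. The block $[a+\frac12,a+1]$ then has slope at least $c_1$.

Let $a'$ maximize $g(\cdot)-c_0(\cdot)$ over the grid points of $[a,a+1]$. Since $g(a+1)-g(a+\frac12)\ge c_1/2>c_0$, we have $a'>a+\frac12$. Moreover
$$g(a')-g(a)\le D(a'-a)-c_1/2\le(D-c_0)(a'-a).$$
So $[a,a']$ is a good window in $[s,4s]$.

Hence there are at least $\frac12\log_2n-O_{d,J}(1)$ disjoint good windows. For $n$ large this contradicts (4.6). ∎

## 5. Proof of Theorem 1

**Proposition 10.** There is $\varepsilon_d>0$ such that
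$$\mathsf a(D/2,\,d/D)\le\alpha/D-\varepsilon_d\qquad\text{for all }\alpha\in[d/2,d].$$

*Proof.* This is a broad–narrow argument [BG] with slabs of variable width. Let $p=D/2$, $\beta=d/D$ and $\kappa=1/(2D^2)$. Take $n,\epsilon_1,K,R$ as in Proposition 9 with $J=[d/2,d]$. Let $w$ be supported in $|t|\le R$, with $[w]_{p,\beta,\Omega}\le1$.

For a $K^2$-cube $B$, let $\lambda_B$ be the largest $\lambda$ such that $\{\tau:\sup_B|u_\tau|^2\ge\lambda\}$ supports a spread measure. It exists because the uniform measure on all caps is spread.

The set $\{\tau:\sup_B|u_\tau|^2>\lambda_B\}$ supports no spread measure. So each of its nonempty subsets has a proportion greater than $K^{\epsilon_1}y^\kappa$ of its velocities within some dyadic distance $y$ of a hyperplane. Remove those caps, and repeat until none remain. Every width used satisfies $y<K^{-\epsilon_1}$, and it is used at most $1+dK^{-\epsilon_1}y^{-\kappa}\ln K\le y^{-\kappa}$ times.

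Replace each cap removed at width $y=1/\rho$ by its ancestor of size $1/\rho$, and keep the maximal caps obtained. On $B$ this gives
$$u=\sum_{K^{\epsilon_1}\le\rho\le K}\ \sum_{\sigma\in\mathcal W_\rho(B)}u_\sigma+O(K^d\lambda_B^{1/2}),$$
where $\mathcal W_\rho(B)$ is a disjoint union of at most $\rho^\kappa$ families that are $(d-1)$-narrow. By Cauchy–Schwarz, Lemma 4, (2.3) and (2.4), the term at scale $\rho$ contributes
$$\lessapprox\rho^{\kappa+2e(p,\beta)}\mathcal A_{p,\beta}(R/\rho^2)\|f\|_2^2$$
to $\int w|u|^2$.

The last term contributes $\lesssim K^{4D}\sum_B\lambda_B\|w\|_{L^p(B)}$. Within each $R$-cube $Q_0$, sort the cubes $B$ by $\lambda_B\sim\lambda$ and $\|w\|_{L^p(B)}\sim b$. Those with $b\le R^{-10D}$ or $\lambda\le R^{-10D}\max_\tau m_\tau(Q_0)$ are negligible, and $O(\log^2R)$ classes remain. Each class satisfies the hypotheses of Proposition 9 with $\gamma\sim b^{-D/2}$. Since $\sum_{Q_0,\tau}m_\tau(Q_0)\lesssim\|f\|_2^2$, the total is $\lessapprox K^{-1}R^{\alpha/D}\|f\|_2^2$.

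Now $e(p,\beta)=\alpha/D-1/D^2$. So (2.5) gives the result with $\varepsilon_d=\min\{1/n,\,1/(2D^2)\}$. ∎

*Proof of Theorem 1.* Apply Corollary 7 with $k=d$, then monotonicity in $p$, then Corollary 7 with $k=D$:
$$2s(\alpha)\le\mathsf a\big(\tfrac d2,1\big)\le\max\Big\{\mathsf a\big(\tfrac D2,\tfrac\alpha d\big),\frac{\alpha-1}d\Big\}\le\max\Big\{\mathsf a\big(\tfrac D2,\tfrac\alpha D\big),\ \frac\alpha d-\frac1D,\ \frac{\alpha-1}d\Big\}.$$
The first entry is at most $\alpha/D-\varepsilon_d$ by Proposition 10. The second equals $\frac\alpha D-\frac{d-\alpha}{dD}$ and exceeds the third. ∎

## 6. Proof of Theorem 2

Now $d=2$. The upper bound at $\alpha=2$ is contained in Theorem 1. So let
$$\alpha=2-j,\qquad 0<j\le c:=\min\Big\{\frac1{13},\frac{3\varepsilon_2}7\Big\},\qquad a_0=\frac{2(\alpha-1)}3 .$$
We show that $\mathsf a(1,1)\le a_0$.

### A slicing lemma

The proof combines Kaufman's averaging argument with $L^2$ smoothing for the planar X-ray transform.

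**Lemma 11.** Let $\delta\le1$ be dyadic and $\Lambda\ge1$. Let $\mu$ be a measure on $[0,1]^3$ with $\mu(B(z,y))\lesssim y^\alpha$ for $y\ge\delta$. For a $\delta$-cube $q$ and a cap $\theta$ of size $\delta$, let $T(q,\theta)$ be the $C\delta$-neighbourhood of the line through the centre of $q$ with velocity $v_\theta$. Put
$$\Theta(q)=\{\theta:\mu(T(q,\theta))>\Lambda\delta\}.$$
Let $\mathfrak c(q)$ be the minimum of $\sum|\sigma|^{2j}$ over covers of $\Theta(q)$ by caps of size at least $\delta$. Then
$$\sum_q\mathfrak c(q)\mu(q)\lesssim\Lambda^{-1/2}\log^2(2/\delta)\,\|\mu\| .$$

*Proof.* We may assume that $\Lambda$ is large and, after enlarging $C$, that $\mu$ is carried by the centres $z$ of the cubes. The dyadic Frostman lemma gives a measure $\nu_z$ of mass $\mathfrak c(q)$ on the unit directions $\omega$ of $\Theta(q)$, with $\nu_z(B(\omega,y))\lesssim y^{2j}$ for $y\ge\delta$. We must bound the mass of $d\mathbf m=d\nu_z(\omega)\,d\mu(z)$. Put $L=\Lambda^{1/2}$.

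Let $e\in S^2$ be random, and let $\pi$ be the orthogonal projection onto $e^\perp$. Since $\alpha<2$ and $2j<1$, for $y\ge\delta$ we have
$$\mathbb E\,\mu\{z':|\pi(z-z')|\le y\}\lesssim\int\min\Big(1,\frac{y^2}{|z-z'|^2}\Big)d\mu(z')\lesssim y^\alpha,$$
$$\mathbb E\,\nu_z\{\omega':|e\cdot(\omega\times\omega')|\le y\}\lesssim\int\min\Big(1,\frac y{|\omega\times\omega'|}\Big)d\nu_z(\omega')\lesssim y^{2j}.$$
Call $z$ *regular* if the first set has measure at most $Ly^\alpha$ for all dyadic $y\in[\delta,1]$. Let $\mathcal G$ be the set of pairs $(z,\omega)$ such that:

- $z$ is regular;
- the second set has measure at most $Ly^{2j}$ for all those $y$;
- regular points carry at least half the mass of the tube of $(z,\omega)$.

By Markov's inequality, each condition fails with probability $\lesssim L^{-1}\log(2/\delta)$. Fix a generic $e$ with $\mathbf m(\mathcal G^c)\lesssim L^{-1}\log(2/\delta)\|\mu\|$.

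Let $\bar\mu$ be the projection of the regular part of $\mu$. Discs of radius $y\ge\delta$ have $\bar\mu$-mass $\lesssim Ly^\alpha$, so strips of width $y$ have mass $\lesssim Ly^{\alpha-1}$. Put $\mathbf n=e\times\omega/|e\times\omega|$, and note that $|e\cdot(\omega\times\omega')|\le|\mathbf n\times\mathbf n'|$. Push $\mathbf m|_{\mathcal G}$ forward to $S^1\times\mathbb R$ by $(z,\omega)\mapsto(\mathbf n,\mathbf n\cdot z)$. Each square of side $1/\rho\ge\delta$ then has mass
$$\lesssim L\rho^{1-\alpha}\cdot L\rho^{-2j}=L^2\rho^{-1-j}. \tag{6.1}$$

Let $\psi\ge0$ be a Schwartz function with compact spectrum and $\psi\ge1$ on $[-C,C]$. Define
$$F_\rho(\mathbf n,a)=\int\rho\,\psi(\rho(\mathbf n\cdot x-a))\,d\bar\mu(x),\qquad G_\rho=F_\rho-F_{\rho/2}.$$
The multiplier $\hat\psi(\zeta/\rho)-\hat\psi(2\zeta/\rho)$ is $O(|\zeta|/\rho)$ and is supported in $|\zeta|\lesssim\rho$. Plancherel in polar coordinates gives
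$$\|G_\rho\|_2^2\lesssim\rho^{-1}\int_{|\xi|\lesssim\rho}|\widehat{\bar\mu}|^2\lesssim\rho\int\bar\mu(B(x,1/\rho))\,d\bar\mu(x)\lesssim L\rho^{j-1}\|\mu\| .$$
The same bound holds for $\rho^{-k}\nabla^kG_\rho$ with $k\le2$. Indeed, differentiation only replaces the kernel by its derivatives and multiplies $\bar\mu$ by bounded polynomials.

By Sobolev embedding, the sum of $\sup|G_\rho|^2$ over a grid of $1/\rho$-squares is $\lesssim L\rho^{1+j}\|\mu\|$. With (6.1), this gives
$$\int_{\mathcal G}|G_\rho(\mathbf n,\mathbf n\cdot z)|^2d\mathbf m\lesssim L^3\|\mu\| .$$
On $\mathcal G$ we have $F_{1/\delta}(\mathbf n,\mathbf n\cdot z)\ge\Lambda/2$, while $F_1\lesssim1$. Telescoping over dyadic $\rho$ gives $\mathbf m(\mathcal G)\lesssim\Lambda^{-2}L^3\log^2(2/\delta)\|\mu\|$. ∎

### The upper bound

Fix a large integer $n$, and let $R=K^{2n}$ with $K$ a large power of two. By (2.2), it suffices to treat weights $H\le1$ supported in $|t|\lesssim R$ with $[H]_1\le1$. A cap has *level* $i$ if its size is $K^{-i}$, where $0\le i\le n$. Let $\tau_0=[0,1]^2$.

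**Exceptional caps.** For dyadic $r\le\ell\le\min(r^2,R)$, apply Lemma 11 on each $\ell$-cube to the rescaled measure $\ell^{-\alpha}H$, with $\delta=r/\ell$ and $\Lambda=K^3$. For each $r$-cube fix an optimal cover.

Call $z$ *good* if the costs $\mathfrak c$ of the covers attached to the cubes containing $z$, over all $(r,\ell)$, sum to less than $1/K$. By Markov's inequality, good points carry at least half the mass of $H$ in every $R$-cube. Repeat the construction for the remaining weight. After $O(\log R)$ rounds the remainder has norm at most $1/R$, and $\mathcal A_{1,1}(R)\lesssim R$ handles it. So it suffices to estimate $\int_{\rm good}H|u|^2$.

For each cap of size $y$ in a cover attached to $z$, take its ancestor of level $i$, where $i$ is the largest integer with $K^{2i}\le1/y$. Let $\mathcal E(z)$ be the family of these ancestors. It has two properties.

- Since $K^{-i}\le Ky^{1/2}$, at good points $\sum_{\sigma\in\mathcal E(z)}|\sigma|^{4j}<K^{4j-1}<1$.
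- Since $K^{2i}\le\ell/r\le r$, the members of level at least $i$ depend only on the $K^{2i}$-cube containing $z$.

Call a cap $\tau$ of level $i$ *exceptional at $z$* if
$$\sum_{\sigma\in\mathcal E(z),\ \sigma\subset\tau}|\sigma|^{4j}\ge|\tau|^{4j}.$$
This depends only on the $K^{2i}$-cube containing $z$. Members of $\mathcal E(z)$ are exceptional, and $\tau_0$ is not exceptional at good points. A non-exceptional cap of level $i$ contains fewer than $K^{4j(i'-i)}$ exceptional caps of level $i'$.

For $\tau$ of level $i$ and a $K^{2i}$-cube $B$, remove from $\tau$ all caps $\sigma\subseteq\tau$ that are exceptional on $B$. Let $u_{\tau,B}$ be the extension of $f$ restricted to what remains. If $\tau$ is exceptional on $B$, then $u_{\tau,B}=0$. Otherwise, everywhere on $\mathbb R^3$,
$$|u_\tau-u_{\tau,B}|^2\lesssim\sum_{i'>i}K^{4j(i'-i)}\sum_{\sigma\subset\tau\text{ of level }i'}|u_\sigma|^2 . \tag{6.2}$$

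**The weights.** Let $X_\tau$ be the set of good points at which no cap containing $\tau$ is exceptional. Put
$$W_{\tau,B}=A_\tau^{3/2}\big(H^{2/3}1_{X_\tau\cap B}\big),\qquad W_\tau=A^{3/2}_\tau\big(H^{2/3}1_{X_\tau}\big).$$

Let $|\tau|=1/\rho$ and $\tilde R=R/\rho^2$. For dyadic $1\le y\le\tilde R$, let $T$ be an $r\times\ell$ tube with velocity $v_\tau$, where $r=\rho y$ and $\ell=\rho^2y$. If an $r$-cube $q$ meets $T\cap X_\tau$, then $\tau\notin\Theta(q)$. Hence
$$\int_{T\cap X_\tau}H\lesssim\Lambda r\ell^{\alpha-1}=\Lambda\rho^{2\alpha-1}y^\alpha .$$
With radii up to $\tilde R$ in the norm, this gives
$$\rho^2\,[W_\tau\circ L_\tau^{-1}]_{3/2}\lesssim\rho^2(\Lambda\rho^{2\alpha-5})^{2/3}=K^2\rho^{2a_0}. \tag{6.3}$$

**The iteration.** Let $S_i$ be the least constant such that
$$\sum_B\int W_{\tau,B}|u_{\tau,B}|^2\le S_i\|f_\tau\|_2^2$$
for all $f$ and all $\tau$ of level $i$, where $B$ runs over $K^{2i}$-cubes. At level $n$ we have $u_{\tau,B}\in\{0,u_\tau\}$. So (2.1), (2.3) and (6.3) give $S_n\lesssim K^2R^{a_0}$. We claim that
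$$S_i\lessapprox S_{i+1}+K^CR^{a_0}\qquad(i<n). \tag{6.4}$$

Let $B'$ run over $K^{2i+2}$-cubes, and $\sigma$ over caps of level $i+1$ in $\tau$. If $B\subset B'$ and $W_{\tau,B}\ne0$, then $u_{\tau,B}=\sum_\sigma u_{\sigma,B'}$. By (2.3), it suffices to bound
$$\sum_{B'}\int W_{\tau,B'}\Big|\sum_\sigma u_{\sigma,B'}\Big|^2 .$$
In the coordinates $L_\tau z$, apply Lemma 6 with $k=3$ and $p=3/2$ to $W_\tau$, and split the sum as in (3.1).

For the first part of (3.1), inequality (6.2) gives $|u_{\sigma,B'}|^2\lesssim\tilde R^{2j}\sum_{\sigma'\subseteq\sigma}|u_{\sigma'}|^2$, where $\sigma'$ runs over all levels. This bound does not depend on $B'$, and $\sum_{B'}W_{\tau,B'}\lesssim W_\tau$. By Lemma 6, Proposition 10, (2.1) and (6.3), the contribution is
$$\lessapprox K^C\rho^{2a_0}\tilde R^{\,2j+\alpha/3-\varepsilon_2}\|f_\tau\|_2^2\le K^CR^{a_0}\|f_\tau\|_2^2 .$$
Here we used $\alpha/3=a_0+j/3$ and $7j/3\le\varepsilon_2$.

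For the narrow part, Lemma 4 with $k=1$ and (2.3) give the bound
$$\lessapprox\sum_{B',\sigma}\int\big(A_\sigma^{3/2}W_{\tau,B'}\big)\big(|u_{\sigma,B'}|^2*\phi_\sigma\big).$$
If $u_{\sigma,B'}\ne0$, then $X_\sigma\cap B'=X_\tau\cap B'$. Since $\Box_\tau\subset C\Box_\sigma$, the function $A_\sigma^{3/2}W_{\tau,B'}$ is then dominated by a sum of $O(1)$ fixed translates of $W_{\sigma,B'}$. The exceptional caps do not depend on $f$, so all translations can be absorbed by modulating $f$. The contribution is therefore $\lessapprox S_{i+1}\|f_\tau\|_2^2$. This proves (6.4).

**Conclusion.** Iterating (6.4) gives $S_0\lessapprox K^CR^{a_0}$. By (2.2) and $H\le H^{2/3}$,
$$\sum_B\int_{B\cap{\rm good}}H|u_{\tau_0,B}|^2\lesssim S_0\|f\|_2^2 .$$
Bound $u-u_{\tau_0,B}$ by (6.2), then use (2.2) and (2.4) with $2e(1,1)=1-j$. We get
$$\mathcal A_{1,1}(R)\lessapprox R^{a_0+C/n}+\max_{K\le\rho\le R^{1/2}}\rho^{1+3j}\mathcal A_{1,1}(R/\rho^2).$$
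Since $j\le1/13$, we have $(1+3j)/2\le a_0$. Apply (2.5) and let $n\to\infty$. This gives $2s(\alpha)\le\mathsf a(1,1)\le a_0$.

### The lower bound

This is Du's example [Du]. Let $h=|\xi|^2$ and $7/4\le\alpha\le2$. Let $N\sim R^{(5-2\alpha)/6}$ be an integer, and let $f$ be the indicator function of
$$\Omega=[0,R^{-1/2}]\times\bigcup_{0\le k<N}\Big[\frac kN,\frac kN+\frac1R\Big].$$
For a small constant $c'$, let $X_R$ be the set of points of $B_{c'R}$ with
$$|x_1|\le c'R^{1/2},\qquad\operatorname{dist}(x_2,2\pi N\mathbb Z)\le c',\qquad\operatorname{dist}(t,2\pi N^2\mathbb Z)\le c'.$$
Then $|X_R|\sim R^\alpha$, and $|Ef|\gtrsim|\Omega|$ on $X_R$. For $1\le r\le R$,
$$|X_R\cap B(z,r)|\lesssim\min(r,R^{1/2})(1+r/N)(1+r/N^2)\lesssim r^\alpha,$$
as one checks at $r=1,N,N^2,R^{1/2},R$. Finally,
$$\int_{X_R}|Ef|^2\gtrsim R^\alpha|\Omega|\,\|f\|_2^2\sim R^{2(\alpha-1)/3}\|f\|_2^2 .$$
The single weight $H=\frac12\sum_{k\ge1}k^{-2}1_{X_{2^k}}$ therefore shows that $s(\alpha)\ge(\alpha-1)/3$. ∎
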